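\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\fk{\mathfrak}
\def\wt{\widetilde}
\def\bfC{\mathbf{C}}
\def\bfP{\mathbf{P}}
\def\bfQ{\mathbf{Q}}
\def\bfR{\mathbf{R}}
\def\bfB{\mathbf{B}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\reg{\mathrm{reg}}
\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\NNef}{NNef}

\begin{document}

\title[Attenuation of singularities on normal spaces]{Attenuation of plurisubharmonic singularities on normal complex spaces}
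\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Demailly's attenuation of the singularities of closed positive $(1,1)$-currents to compact normal complex spaces. All singularities with Lelong number less than $c$ can be removed, and the others made analytic, with a loss of positivity bounded by a power of $c$. As a consequence, we prove the transcendental version of the Boucksom--Broustet--Pacienza conjecture: on a compact normal K\"ahler space of any dimension, the non-nef locus of a pseudoeffective class equals its restricted non-K\"ahler locus. No condition other than normality is imposed on the singularities of the space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout the paper, $X$ is a \emph{compact connected normal complex space} of dimension $n\ge1$, with a Hermitian form $\omega$ and a fixed resolution $\pi\colon Y\to X$. We study whether small Lelong numbers of a positive current on $X$ can be removed at a small cost in positivity. We begin with the smooth case and with the problem on base loci to which this question leads.

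\subsection{Background}

\subsubsection{Demailly's regularization theorem}
Let $\theta$ be a smooth real $(1,1)$-form with local potentials, and let $\varphi$ be a $\theta$-plurisubharmonic ($\theta$-psh) function on $X$. For $c>0$, set
\[E_c(\varphi)\coloneqq\pi\big(\{y\in Y\colon\nu(\varphi\circ\pi,y)\ge c\}\big),\qquad E_+(\varphi)\coloneqq\bigcup_{c>0}E_c(\varphi),\]
where $\nu$ is the Lelong number. By the theorems of Siu and Remmert, $E_c(\varphi)$ is a proper analytic subset. The set $E_+(\varphi)$ does not depend on $\pi$: it consists of the points $x$ such that $\varphi\le\delta\log\dist(\cdot,x)+O(1)$ for some $\delta>0$ (see Corollary \ref{cor-izumi}).

When $X=Y$ is smooth, Demailly \cite{Dem92,Dem94}, building on Kiselman's local method (see \cite{Kis94}), showed that $\varphi$ can be replaced by less singular functions which are smooth outside $E_c(\varphi)$, with a loss of positivity $O(c)\,\omega$. He also constructed approximations with analytic singularities. These results are the basis of Boucksom's theory of non-nef and non-K\"ahler loci \cite{Bou04}.

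\subsubsection{The Boucksom--Broustet--Pacienza conjecture}
Let $X$ be projective and let $D$ be a pseudoeffective $\bfR$-Cartier divisor. The \emph{non-nef locus} $\NNef(D)$ is the union of the centers of the divisorial valuations along which $D$ has positive numerical asymptotic order of vanishing. Boucksom--Broustet--Pacienza \cite{BBP13} conjectured that it equals the restricted base locus $\bfB_-(D)$. The smooth case is proved in \cite{Nak04,ELMNP06}. Cacciola--Di Biagio \cite{CDB13} proved the conjecture for varieties of klt type and for normal surfaces.

The statement has a transcendental form. Suppose that $\omega$ is K\"ahler and that $\alpha\in H^{1,1}_{\mathrm{BC}}(X)$ is pseudoeffective. Let $\NNef(\alpha)$ be the image under $\pi$ of Boucksom's non-nef locus of $\pi^*\alpha$. Let the \emph{non-K\"ahler locus} $\bfB_+(\alpha)$ be the intersection of the polar sets of the K\"ahler currents with analytic singularities in $\alpha$; it is $X$ if there is no such current. The \emph{restricted non-K\"ahler locus} is
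\[\bfB_-(\alpha)\coloneqq\bigcup_{\varepsilon>0}\bfB_+(\alpha+\varepsilon\{\omega\}).\]

\begin{conjecture}[Transcendental version of the Boucksom--Broustet--Pacienza conjecture]\label{conj}
On a compact normal K\"ahler space, $\NNef(\alpha)=\bfB_-(\alpha)$ for every pseudoeffective class $\alpha$.
\end{conjecture}

\subsubsection{The difficulty on singular spaces}
One can regularize $\varphi\circ\pi$ on $Y$, but the loss is then measured by a Hermitian form on $Y$. Converting it into a multiple of $\pi^*\omega$ creates poles along the exceptional divisor. The resulting current on $X$ is singular along all of $X_{\mathrm{sing}}$, wherever the poles of $\varphi$ may lie.

Smooth approximation on singular spaces is available when the reference form is K\"ahler; see \cite{CGZ13,CC24}. These results do not treat classes which are not nef. For such classes, Hacon--P\u{a}un \cite{HP24} work with currents that acquire analytic singularities on a resolution. We know of no earlier result which removes the extra poles on an arbitrary normal complex space.

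\subsection{Main results}
We say that $\psi$ has \emph{analytic singularities along} $S$ if $\psi$ is smooth outside $S$ and $\psi=a\log|\fk a|+O(1)$, where $a\in\bfQ_{>0}$ and $\fk a\subseteq\cO_X$ is a coherent ideal with zero set $S$.

\begin{theorem}\label{thm-A}
There are $\gamma>0$ and $C>0$, depending only on $X$, $\pi$, $\omega$ and $\theta$, with the following property. For every $\theta$-psh function $\varphi$ and every $c\in(0,1]$, there is a quasi-psh function $\psi$ on $X$ such that
\begin{enumerate}
\item $\psi\ge\varphi$;
\item $\theta+\ddc\psi\ge-Cc^{\gamma}\omega$;
\item $\psi$ has analytic singularities along $E_c(\varphi)$.
\end{enumerate}
\end{theorem}

Here $X$ need not be K\"ahler. In contrast with the smooth case, we do not obtain $\gamma=1$, and we do not construct a sequence decreasing to $\varphi$. Neither is needed for Conjecture \ref{conj}.

\begin{theorem}\label{thm-B}
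Assume that $\omega$ is K\"ahler, and let $\alpha=\{\theta\}\in H^{1,1}_{\mathrm{BC}}(X)$.
\begin{enumerate}
\item If $\alpha$ is big, then $\bfB_+(\alpha)$ is the intersection of the sets $E_+(\varphi)$ over all K\"ahler currents $\theta+\ddc\varphi$. Moreover, $\alpha$ contains a K\"ahler current with analytic singularities along $\bfB_+(\alpha)$.
\item If $\alpha$ is pseudoeffective, then $\NNef(\alpha)=\bfB_-(\alpha)$. That is, Conjecture \ref{conj} holds.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm-A} is an iteration. Let $K_\lambda$ be the Kiselman transform of $\varphi$ with slope $\lambda$, formed with the balls of $X$. Suppose that $K_\lambda$ has a quasi-psh majorant with loss of positivity $a$. It also has one with loss $O(\lambda)$, if we allow logarithmic poles along a fixed analytic set. In a suitable convex combination of the two, the poles are weak enough to be removed, one stratum after another. This gives a majorant of $K_{\lambda/D}$ with loss $(1-\eta)a+O(\lambda)$, where $D$ and $\eta$ are fixed.

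The removal of poles rests on a uniform form of Izumi's inequality, which compares suprema on balls of different radii at all points of $X$. The gluing of functions follows the methods of Richberg \cite{Ric68}, P\u{a}un \cite{Pau98} and Demailly--P\u{a}un \cite{DP04}. In Section \ref{sec-analytic} we glue along pinched neighborhoods, as Collins--Tosatti do in \cite{CT15}.

\subsection*{Organization}
Section \ref{sec-prelim} collects the tools. Section \ref{sec-izumi} proves the uniform Izumi inequality. In Section \ref{sec-inner} we construct psh models of $K_\lambda$ near a subvariety, and in Section \ref{sec-remove} we carry out the iteration. Theorem \ref{thm-A} is proved in Section \ref{sec-analytic}, and Theorem \ref{thm-B} in Section \ref{sec-loci}.

\subsection*{Notations and Conventions}
\begin{itemize}[leftmargin=1em]
\item A \emph{chart} is a closed embedding of an open subset of $X$ into a domain of some $\bfC^N$. We fix a distance on $X$, of diameter at most $1$, which is locally bi-Lipschitz to the Euclidean distance in the charts. We fix a Riemannian distance on $Y$ for which $\pi$ is $1$-Lipschitz. Open balls are denoted by $B(x,r)$ and $B_Y(y,r)$.
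\item For an analytic set $A\subsetneq X$, put $\tau_A\coloneqq1-\log\dist(\cdot,A)$, with $\tau_\emptyset\coloneqq1$.
\item For a continuous form $\gamma_0$, a quasi-psh function $u$ is \emph{$\gamma_0$-psh} if $\gamma_0+\ddc u\ge0$.
\item The letter $C$ denotes a positive constant which may change from line to line.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

\subsection{Plurisubharmonic functions and patching}
Since $X$ is normal, a psh function defined outside a nowhere dense analytic set, and locally bounded above on $X$, has a unique psh extension, given by upper limits. A psh function restricts on an irreducible subvariety to a psh function or to $-\infty$. See \cite{FN80} and \cite[\S1]{Dem85}.

Let $V_j'\Subset V_j$ be finitely many open subsets of a compact Hermitian space. Choose smooth functions $-1\le\chi_j\le0$, equal to $0$ on $V'_j$ and to $-1$ outside a compact subset of $V_j$. Let $\cN\subseteq\bigcup V_j'$ be open. Suppose that $\psi_j$ is $\gamma_0$-psh on $\cN\cap V_j$ and that $\psi_j\le\psi_k+\delta$ on the overlaps. Then
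\begin{equation}\label{eq-patch}
\max_j(\psi_j+\delta\chi_j)\quad\text{is $(\gamma_0+C\delta\omega)$-psh on }\cN,
\end{equation}
because the $j$-th term can be omitted near $\partial V_j$. Here $C$ depends only on the $\chi_j$. After increasing $\delta$, one may use a regularized maximum instead.

\subsection{Weights of ideals}
Let $\fk a\ne0$ be a coherent ideal with local tuples of generators $h_j$. Patching the functions $\log|h_j|$ by a regularized maximum gives a quasi-psh function $\ell_{\fk a}\le-1$ with $\ell_{\fk a}=\log|h_j|+O(1)$. For an analytic set $A$, we write $\ell_A\coloneqq\ell_{\cI_A}$. \L ojasiewicz's inequality \cite[Theorem 6.4]{BM88} gives
\[C^{-1}\tau_{V(\fk a)}\le-\ell_{\fk a}\le C\tau_{V(\fk a)}.\]
Let $\wt X$ be the blow-up of $\fk a$, with a Hermitian form $\wt\omega$. If $e$ is a local generator of $\fk a\cO_{\wt X}$, then $\ell_{\fk a}-\log|e|$ is smooth on $\wt X$. As $h_j$ embeds $\wt X$, locally over $X$, into the product of $X$ with a projective space, we have
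\begin{equation}\label{eq-blowup}
C\omega+\ddc\ell_{\fk a}\ge C^{-1}\wt\omega\quad\text{on }X\setminus V(\fk a).
\end{equation}

\begin{definition}
A finite function $q$ on $X\setminus A$ is \emph{moderate along} $A$ if there is $Q>0$ such that $|q(x)-q(x')|\le Q$ whenever $\dist(x,x')\le e^{-Q\tau_A(x)}$.
\end{definition}

For example, $\ell_{\fk a}$ is moderate along every analytic set containing $V(\fk a)$. For a quasi-psh function, it suffices to check the condition on a dense Zariski open set.

\subsection{Demailly's approximation}
We denote the multiplier ideal of $u$ by $\cJ(u)$.

\begin{theorem}[{\cite[\S3]{Dem92}; see also \cite[Theorem 3.2]{DP04}}]\label{thm-dem}
Let $(Y',\omega')$ be a compact Hermitian manifold, $\gamma_0$ a continuous real $(1,1)$-form, and $u$ a $\gamma_0$-psh function. There are $\varepsilon_m\to0$ and $(\gamma_0+\varepsilon_m\omega')$-psh functions $u_m\ge u$, smooth outside their poles, such that $u_m=\frac1m\log|\cJ(mu)|+O(1)$.
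\end{theorem}

In particular, $u_m$ is smooth if $u$ is bounded. The mean value inequality for the generators of $\cJ(mu)$ gives, for $0<r\le1$,
\begin{equation}\label{eq-mean}
u_m(y)\le\sup_{B(y,r)}u+\frac nm\log\frac1r+C_m\qquad(\dim Y'\le n).
\end{equation}

\subsection{The Kiselman transform}
From now until the end of Section \ref{sec-analytic}, fix a $\theta$-psh function $\varphi\le0$ and $c\in(0,1]$, and put $S\coloneqq E_c(\varphi)$. Define
\[M(x,s)\coloneqq\sup_{B(x,e^{-s})}\varphi,\qquad K_\lambda(x)\coloneqq\inf_{s\ge0}\big(M(x,s)+\lambda s\big).\]
The function $M$ is nonincreasing in $s$. The function $K_\lambda$ is nondecreasing in $\lambda$, and $\varphi\le K_\lambda\le0$.

\begin{lemma}\label{lem-lower}
There is $C$, depending on $\varphi$ and $c$, such that
\[M(x,s)\ge-2cs-C\tau_S(x)\qquad(x\notin S,\ s\ge0).\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm-dem} to $u=\varphi\circ\pi$, with $m\ge n/c$. Since $u_m\ge u$, the ideal $\cJ(mu)$ has order less than $mc$ at every point outside $\pi^{-1}(S)$. Thus the derivatives of order less than $mc$ of its local generators have no common zero outside $\pi^{-1}(S)$. By \L ojasiewicz's inequality, one of them has modulus at least $e^{-C\tau_S(x)}$ at a point $y\in\pi^{-1}(x)$. Cauchy's estimates give $\sup_{B_Y(y,r)}u_m\ge c\log r-C\tau_S(x)$. Now apply \eqref{eq-mean} with $r=e^{-s}/2$.
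\end{proof}

We will use Kiselman's minimum principle \cite{Kis78} in the following form. Let $s_-$ and $-s_+$ be psh on a manifold, with $s_-<s_+$; the case $s_+\equiv+\infty$ is allowed. If $F(x,\operatorname{Re}\zeta)$ is psh on $\{s_-(x)<\operatorname{Re}\zeta<s_+(x)\}$, then $\inf_{s_-(x)<s<s_+(x)}F(x,s)$ is psh or identically $-\infty$.

\section{A uniform Izumi inequality}\label{sec-izumi}

Izumi's theorem \cite{Izu85} compares divisorial valuations centered at a fixed normal point; see \cite{BFJ14} for a refinement and \cite[Appendix A]{BBEGZ19} for Lelong numbers. We need a version at finite scales which is uniform in the point. Its proof applies Moser's logarithmic energy estimate \cite{Mos61} on curves.

\begin{proposition}\label{prop-izumi}
There are $\kappa\ge2$, $\sigma_0>0$ and $C>0$ with the following property. Let $x\in X$, $\sigma\ge\sigma_0$ and $\delta>0$. Let $u\le0$ be psh on $B(x,e^{-\sigma})$, with $\sup_{B(x,e^{-\kappa\sigma})}u>-\delta$. Then
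\[\sup_{B_Y(y,e^{-s})}u\circ\pi\ge-C\delta\,\frac s\sigma\qquad\text{for all }y\in\pi^{-1}(x),\ s\ge\sigma.\]
\end{proposition}

\begin{proof}
By compactness, we may restrict $x$ to a small neighborhood of a given point. On a larger neighborhood $U$, choose a finite proper map $f=(f',\zeta)\colon U\to\Delta^{n-1}\times\Delta$ of degree $k$ which is a covering outside $\{P(z',\zeta)=0\}$. Here $P$ is monic in $\zeta$ of degree $b\ge1$, with discriminant $P_0(z')\not\equiv0$. Write $f(x)=(a',a)$ and $R=e^{-\sigma}$. We take $R$ sufficiently small. All constants are independent of $x$, $R$ and $u$.

\smallskip
\emph{Step 1: a neighborhood with connected slices.}
Put $r_i=R^{2k5^i}$ for $0\le i\le b$. One of the disjoint annuli $\{r_i^5<|\zeta-a|\le r_i\}$ contains no root of $P(a',\cdot)$. For this $i$, set $r=r_i/2$ and $r'=r^{4b}$. On $\{r^3\le|\zeta-a|\le r\}$ we have $|P(a',\zeta)|\ge(r^3/2)^b$. Hence
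\begin{equation}\label{eq-gap}
P(z',\zeta)\ne0\quad\text{if }|z'-a'|<r'\text{ and }r^3\le|\zeta-a|\le r.
\end{equation}
Let $\Pi=\{|z'-a'|<r',\ |\zeta-a|<r\}$, and let $\Omega$ be the connected component of $f^{-1}(\Pi)$ containing $x$.

Each coordinate of a chart satisfies a monic equation of degree $k$ with coefficients holomorphic on the base. Its values on $\Omega$ therefore lie within $Cr^{1/k}$ of $k$ fixed numbers. As $\Omega$ is connected, it has diameter at most $Cr^{1/k}$, and so $\Omega\subseteq B(x,R)$. On the other hand, two nearby points of $U$ are joined by a path whose length is bounded by a fixed positive power of their distance \cite[Theorem 6.10]{BM88}. We can thus fix $\kappa$ so large that
\[B(x,R^{\kappa-1})\subseteq\Omega,\qquad r'\ge2R^{\kappa/2}.\]

We claim that $\Omega\cap\{f'=z'\}\setminus\{P\circ f=0\}$ is connected when $P_0(z')\ne0$. By normality, $\Omega\setminus\{(PP_0)\circ f=0\}$ is a connected covering of $\Pi\setminus\{PP_0=0\}$. The latter set is a bundle of punctured discs over $\{|z'-a'|<r',\ P_0\ne0\}$, with the section $\zeta=a+r/2$. Its fundamental group is generated by the loops in a fiber and the loops in the section. By \eqref{eq-gap}, the covering is trivial over the section. So the loops in a fiber act transitively, which proves the claim.

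\smallskip
\emph{Step 2: an estimate on a slice.}
Fix an exponent $m>\kappa$ and put $t=R^m$. Let $p,p'\in\Omega$ satisfy $f'(p)=f'(p')=z'$ and lie over $\{|\zeta-a|<r^2\}$. Assume that $P_0(z')\ne0$ and that the roots of $P(z',\cdot)$ are at distance at least $t$ from each other, from $\zeta(p)$ and from $\zeta(p')$. We show that the sheet of the slice through $p'$ over $\{|\zeta-\zeta(p')|<t\}$ contains a point $p''$ with
\begin{equation}\label{eq-slice}
u(p'')\ge C\big(u(p)-\delta\big),
\end{equation}
where $C$ depends on $m$.

We may assume $u(p)>-\infty$. The function $g=\delta-u$ is positive and superharmonic on the normalization $\Sigma$ of the slice. Hence
\[\int_\Sigma\chi^2|d\log g|^2\le4\int_\Sigma|d\chi|^2\]
for every compactly supported Lipschitz function $\chi$. Take $\chi=1$ for $|\zeta-a|\le r^{5/4}$ and $\chi=0$ for $|\zeta-a|\ge r/2$, with $\chi$ affine in $\log|\zeta-a|$ in between. This gives
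\begin{equation}\label{eq-energy}
\int_{\Sigma\cap\{|\zeta-a|<r^{5/4}\}}|d\log g|^2\le C/\sigma.
\end{equation}

Mark $\zeta(p)$, $\zeta(p')$ and the roots lying in $\{|\zeta-a|<r^3\}$. There are at most $b+2$ marked points. So we can choose $\zeta_0$ with $|\zeta_0-a|=r^{3/2}$ such that each segment from $\zeta_0$ to a marked point makes an angle at least $C^{-1}$ with every line through two distinct marked points. The loops which follow such a segment and circle a root at radius $t/2$ generate the fundamental group of the punctured disc. By Step 1, any two points over $\zeta_0$ are joined by lifting at most $k$ of these loops or their inverses. Thus $p$ and $p'$ are joined by the lift of boundedly many segments and circles.

Along a segment directed to a marked point $\zeta_1$, use discs with center $\zeta$ and radius $C^{-1}\max(|\zeta-\zeta_1|,t)$. Along the circles, use discs of radius $C^{-1}t$. For large $C$, these discs contain no root. We obtain a chain of at most $C\log(1/t)\le C\sigma$ lifted discs with bounded overlap. The first is centered at $p$ and the last at $p'$. Consecutive discs have comparable radii and share a fixed fraction of their areas.

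By Poincar\'e's inequality, the Cauchy--Schwarz inequality and \eqref{eq-energy}, the means of $\log g$ on the first and last discs differ by at most $(C\sigma)^{1/2}(C/\sigma)^{1/2}\le C$. The first mean is at most $\log g(p)$, since $\log g$ is superharmonic. This proves \eqref{eq-slice}.

\smallskip
\emph{Step 3: conclusion.}
Let $\pi'\colon Y'\to U$ be a resolution dominating $\pi^{-1}(U)$, on which the zeros of $(PP_0)\circ f\circ\pi'$ and of the Jacobian of $f\circ\pi'$ form a normal crossing divisor. We work in a fixed compact part of $Y'$, covered by finitely many coordinate charts. Call a point \emph{good} if its distance from this divisor is at least $R^{\kappa+1}$. Good points fill more than half of every coordinate ball of radius $R^\kappa$. At a good point, $|P|$, $|P_0|$ and the Jacobian are bounded below by a fixed power of $R$.

Lift a point of $B(x,R^\kappa)$ where $u>-\delta$. The sub-mean value inequality on the ball of radius $R^\kappa$ about the lift gives a good point whose image $p_1\in B(x,CR^\kappa)$ satisfies $u(p_1)\ge-2\delta$.

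Next, lift $y$ to $y'\in Y'$. Choose a good point in $B(y',R^\kappa)$, and let $x_1$ be its image. Fix $m$ large and put $t=R^m$. By the quantitative inverse function theorem, $B(y',2R^\kappa)$ contains an open set $G$ which $f\circ\pi'$ maps biholomorphically onto $\{|z'-f'(x_1)|<t,\ |\zeta-\zeta(x_1)|<t\}$. For large $m$, the separation hypothesis of Step 2 holds at $p_1$ and at the points of $\pi'(G)$, all of which lie in $\Omega$.

Apply Step 2 from $p_1$ to a point over $\zeta=a+r^2/2$. We get $p_2$ with $u(p_2)\ge-C\delta$ and $r^2/4<|\zeta(p_2)-a|<r^2$. By \eqref{eq-gap}, there is a sheet through $p_2$ over $\{|z'-a'|<r'\}\times\{\zeta(p_2)\}$. On it, $u$ is a nonpositive psh function of $z'$. This function is defined on the ball of radius $R^{\kappa/2}$ about $f'(x_1)$, and is at least $-C\delta$ at a point within $CR^\kappa$ of the center. Suprema on concentric balls are convex in the logarithm of the radius. So the sheet contains a point $p_3$ with $|f'(p_3)-f'(x_1)|<t$ and $u(p_3)\ge-C\delta$.

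Apply Step 2 again, from $p_3$ to the point of $\pi'(G)$ over $(f'(p_3),\zeta(x_1))$. It follows that
\[\sup_{B(y',2R^\kappa)}u\circ\pi'\ge-C\delta.\]
Since $u\circ\pi'\le0$ on $B(y',R/C)$, convexity gives $\sup_{B(y',e^{-s}/C)}u\circ\pi'\ge-C\delta s/\sigma$ for all $s\ge\sigma$. The map $Y'\to Y$ is locally Lipschitz, and the proposition follows.
\end{proof}

\begin{corollary}\label{cor-izumi}
There is $C_0$, depending only on $X$ and $\pi$, such that the following hold.
\begin{enumerate}
\item Let $\lambda>0$, and let $\sigma$ be large in terms of $\theta$ and $\lambda$. If $M(x,\sigma)-M(x,\kappa\sigma)\le\lambda\sigma$, then for $s\ge\sigma$ and $y\in\pi^{-1}(x)$,
\[M(x,s)\ge\sup_{B_Y(y,e^{-s})}\varphi\circ\pi\ge M(x,\sigma)-C_0\lambda s.\]
\item There is $\delta>0$ such that $\varphi\le-\delta\tau_S+O(1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A local potential of $\theta$ oscillates by $O(e^{-\sigma})$ on $B(x,e^{-\sigma})$. Adding it to $\varphi$ and subtracting the supremum, we deduce (1) from Proposition \ref{prop-izumi}.

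For (2), take $\lambda=c/(2C_0)$. The conclusion of (1) bounds all Lelong numbers over $x$ by $c/2$. So its hypothesis fails at every $x\in S$. Hence $M(x,\kappa\sigma)\le-\lambda\sigma$ for all large $\sigma$, uniformly in $x\in S$.
\end{proof}

\section{The Kiselman transform near a subvariety}\label{sec-inner}

Let $Z\subseteq X$ be an irreducible analytic set, possibly $X$ itself, and let $Z'$ be an analytic set not containing $Z$. We show that near $Z$ a truncation of $K_\lambda$ agrees, up to $O(\lambda)$ and a logarithmic pole, with a quasi-psh function whose loss of positivity is $O(\lambda)$. The constants $C$ in this section are independent of $\theta$, $\varphi$, $c$ and $\lambda$.

\begin{lemma}\label{lem-proj}
There is a coherent ideal $\fk e$ whose zero set $W$ satisfies $Z'\subseteq W\subseteq Z\cup Z'$ and $Z\not\subseteq W$, with the following property. Let $\wt X$ be the blow-up of $\fk e$ and $\wt Z$ the strict transform of $Z$. Then $\wt Z$ is covered by finitely many open sets $V_j^+\subseteq\wt X$, each lying over a chart, and there are linear maps $f_j\colon\bfC^N\to\bfC^n$ and constants $p,C\ge1$ such that
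\[|f_j(x'-z)|\ge C^{-1}|x'-z|\]
whenever $z\in(Z\setminus W)\cap V_j^+$, $x'\in X$ and $|x'-z|\le C^{-1}e^{p\ell_{\fk e}(z)}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the blow-up of $X\times Z$ along the diagonal copy of $Z$, and let $D$ be its exceptional divisor. In a chart, $\Gamma$ is the closure of $\{(x',z,[x'-z])\}$ in $X\times Z\times\bfP^{N-1}$. The general fiber of $D\to Z$ has dimension at most $n-1$. By Hironaka's flattening theorem \cite{Hir75}, there is a nonzero ideal on $Z$ after whose blow-up the strict transform of $D$ is flat. Let $\fk e$ be the product of its preimage in $\cO_X$ with $\cI_{Z'}$. Over $\wt Z$, all fibers of the strict transform $\wt D$ have dimension at most $n-1$, and $\wt D=D$ over $Z\setminus W$.

Given a point of $\wt Z$, choose a linear map $f$ to $\bfC^n$ such that $\bfP(\ker f)$ misses the fiber of $\wt D$ there. For some $\varepsilon>0$, we have $|f(\xi)|>\varepsilon|\xi|$ on the fibers of $\wt D$ over a compact semianalytic neighborhood $K$ of this point. Consider the compact subanalytic set of $(x',z,[\xi])\in\Gamma\times_ZK$ such that $|f(\xi)|\le\varepsilon|\xi|$ and $|x'-z|$ is at most a small fixed number. On this set, $x'=z$ implies $z\in W$. By \L ojasiewicz's inequality, $e^{p\ell_{\fk e}(z)}\le C|x'-z|$ on it. This is the assertion near the given point, and $\wt Z$ is compact.
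\end{proof}

Set
\[w\coloneqq w_0-\ell_{\fk e},\qquad\rho\coloneqq-\alpha_0\ell_Z,\qquad\beta\coloneqq\frac1{3\kappa},\qquad L\coloneqq\frac{p+2}\beta.\]
Here $w_0$ is a large constant, which may depend on $\theta$ and $\lambda$. The number $\alpha_0>0$ is fixed so that $\dist(x,Z)\le e^{-2\rho(x)}$ whenever $\rho(x)$ is large. For $Z\ne X$, let $\cN$ be the interior of
\[\big\{x\in X_{\reg}\setminus(Z\cup W)\colon\rho>Lw,\ M(x,\beta\rho)-M(x,\rho/3)<2\lambda\rho\big\}.\]
For $Z=X$, put $\rho\equiv+\infty$ and $\cN=X_{\reg}\setminus W$. In both cases define
\[H^*(x)\coloneqq\inf_{(p+1)w(x)\le s\le\rho(x)}\big(M(x,s)+\lambda s\big).\]

\begin{proposition}\label{prop-inner}
There is $C_1$ with the following property. Let $\lambda\ge4c$ and $B\ge C_1$, and let $w_0$ be sufficiently large. Then there is a $(\theta+C_1B\lambda\omega)$-psh function $v$ on $\cN$ such that
\[H^*-C_1\lambda\le v+B\lambda w\le H^*+C_1\lambda.\]
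Moreover, if $Z\ne X$, then for $x\in\cN$ and $s,s'\in[\rho/2,3\rho/2]$,
\begin{equation}\label{eq-lip}
|M(x,s)-M(x,s')|\le C_1\lambda(1+|s-s'|).
\end{equation}
\end{proposition}

\begin{proof}
Refining the cover, we may assume that $\fk e$ has a generator $e_j$ on $V_j^+$ and that $\cI_Z$ has a tuple of generators $h_j$ on the corresponding chart. Choose $V_j'\Subset V_j\Subset V_j^+$ such that the $V_j'$ cover $\wt Z$. Let $g_j$ be a potential of $\theta$ on the chart; we may take the charts Stein and contractible, so that $g_j$ exists.

Let $x\in\cN$, and let $z\in Z$ be a nearest point. Since $\dist(x,z)\le e^{-2Lw(x)}$, we have $\ell_{\fk e}(z)=\ell_{\fk e}(x)+O(1)$. The distance between $x$ and $z$ in $\wt X$ also tends to $0$ uniformly as $w_0\to\infty$. Hence, for large $w_0$, we have $\cN\subseteq\bigcup V_j'$, and for $x\in\cN\cap V_j$ Lemma \ref{lem-proj} gives
\begin{equation}\label{eq-proper}
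|f_j(x'-x)|\ge C^{-1}|x'-x|-Ce^{-2\rho(x)}\quad\text{if }x'\in X,\ |x'-x|\le e^{-pw(x)}.
\end{equation}

For $s>(p+\frac12)w(x)$, put
\[\Omega_j(x,s)\coloneqq\big\{x'\in X\colon|x'-x|<e^{-pw(x)},\ |f_j(x'-x)|<e^{-s}\big\},\]
and let $M_j(x,s)\coloneqq\sup_{\Omega_j(x,s)}(\varphi+g_j)-g_j(x)$. By \eqref{eq-proper}, $\Omega_j(x,s)$ lies in a ball about $x$ of radius $C(e^{-s}+e^{-2\rho})$, which is much smaller than $e^{-pw}$. So $f_j$ maps $\Omega_j(x,s)$ properly, hence finitely, onto a ball of $\bfC^n$, and the first condition in its definition can be kept fixed when $(x,s)$ varies slightly.

The maximum of $\varphi+g_j$ on the fibers of this finite map defines a psh function $U$ on a ball. Locally in $(x,s)$,
\[M_j(x,s)+g_j(x)=\sup_{|\xi|<1}U\big(f_j(x)+e^{-s}\xi\big).\]
Thus $M_j(x,\operatorname{Re}\zeta)+g_j(x)$ is psh in $(x,\zeta)$. In particular, $M_j$ is convex in $s$.

For large $w_0$, the oscillation of $g_j$ on $\Omega_j(x,s)$ is at most $\lambda$. Comparing $\Omega_j$ with balls, we obtain
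\begin{equation}\label{eq-compare}
M_j(x,s+C)-\lambda\le M(x,s)\le M_j(x,s-C)+\lambda
\end{equation}
for $(p+1)w\le s\le3\rho/2$. Suppose $Z\ne X$. By \eqref{eq-compare} and the definition of $\cN$, the function $M_j$ decreases by at most $C\lambda\rho$ on $[\beta\rho+C,\rho/3-C]$. As $\beta\le1/6$, convexity shows that $M_j$ is $C\lambda$-Lipschitz for $s\ge\rho/3$. Together with \eqref{eq-compare}, this proves \eqref{eq-lip}.

Now let $s_-=(p+1)(w_0-\log|e_j|)$ and $s_+=-\alpha_0\log|h_j|$. By the minimum principle,
\[\psi_j(x)\coloneqq\inf_{s_-(x)<s<s_+(x)}\big(M_j(x,s)+\lambda s\big)\]
is $\theta$-psh on $\cN\cap V_j$. We have $s_-=(p+1)w+O(1)$ and $s_+=\rho+O(1)$. Moving the lower endpoint by $O(1)$ changes the infimum by $O(\lambda)$, because $M_j$ is nonincreasing. The same holds for the upper endpoint, by the Lipschitz bound. Hence \eqref{eq-compare} gives $\psi_j=H^*+O(\lambda)$, and this is finite outside $S$ by Lemma \ref{lem-lower}.

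Apply \eqref{eq-patch} on $\wt X$. We get a $(\theta+C\lambda\wt\omega)$-psh function on $\cN$ equal to $H^*+O(\lambda)$. Subtracting $B\lambda w$ and using \eqref{eq-blowup}, we obtain $v$.
\end{proof}

\section{Removing the poles}\label{sec-remove}

The goal of this section is the following weaker form of Theorem \ref{thm-A}.

\begin{theorem}\label{thm-moderate}
There is a $(\theta+Cc^\gamma\omega)$-psh function $q\ge\varphi$ which is moderate along $S$. The constants $C,\gamma>0$ are independent of $\varphi$ and $c$.
\end{theorem}

We first describe $H^*$ very close to $Z$, keeping the notation of Section \ref{sec-inner}.

\begin{lemma}\label{lem-deep}
Let $\lambda\ge4c$ and $\tau=\tau_{W\cup S}$. If $Q$ is large, then $H^*(x')-H^*(x)$ is bounded for $x,x'\in\{\rho\ge Q\tau\}$ with $\dist(x,x')\le e^{-Q\tau(x)}$.
\end{lemma}

\begin{proof}
Here the constants may depend on all the data. Lemma \ref{lem-lower} gives $M(x,s)+\lambda s\ge\lambda s/2-C\tau$, whereas $H^*\le(p+1)\lambda w\le C\tau$. So only $s\le Q\tau/2$ matters in the infimum, if $Q$ is large. For such $s$ and a fixed large $C$, the number $s+C$ is admissible at $x'$, and $M(x',s+C)\le M(x,s)$. Thus $H^*(x')\le H^*(x)+C\lambda$. The reverse bound is proved in the same way.
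\end{proof}

Apply Section \ref{sec-inner} to $Z=X$ and $Z'=X_{\mathrm{sing}}$, and denote the resulting set $W$ by $A_1$. In this case $K_\lambda\le H^*\le(p+1)\lambda w$. Take a fixed large $B$ in Proposition \ref{prop-inner} and add a constant to $v$. By Lemma \ref{lem-deep}, for each $\lambda\ge4c$ we obtain a function $q^{(1)}$, bounded above, such that
\begin{equation}\label{eq-first}
\begin{gathered}
q^{(1)}\text{ is $(\theta+C\lambda\omega)$-psh and moderate along }A_1\cup S,\\
q^{(1)}\ge K_\lambda-B_1\lambda\tau_{A_1}.
\end{gathered}
\end{equation}
The constants $C$ and $B_1$ are independent of $\varphi$, $c$ and $\lambda$.

In the rest of this section, we construct and compare functions on the manifold $X^\circ=X\setminus A_1$. They are all bounded above, so they extend to $X$. Put $D\coloneqq2+6\kappa C_0$.

\begin{lemma}\label{lem-step}
Let $A\subseteq A_1$ be a nonempty analytic set, and let $B_0>0$. There are an analytic set $W\subsetneq A$ and constants $\eta\in(0,1)$ and $B_0',C>0$, all independent of $\varphi$, $c$ and $\lambda$, with the following property. Let $\lambda\ge4c$ and $a_0,a\ge0$. Suppose that
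\begin{enumerate}
\item $q_0$ is $(\theta+a_0\omega)$-psh, is moderate along $S$, and satisfies $q_0\ge K_{D\lambda}$;
\item $q$ is $(\theta+a\omega)$-psh, is moderate along $A\cup S$, and satisfies $q\ge K_{D\lambda}-B_0D\lambda\tau_A$.
\end{enumerate}
Then there is a $\big(\theta+((1-\eta)a_0+\eta a+C\lambda)\omega\big)$-psh function $q'$, moderate along $W\cup S$, such that $q'\ge K_\lambda-B_0'\lambda\tau_W$.
\end{lemma}

\begin{proof}
Let $Z$ be an irreducible component of $A$ and $Z'$ the union of the other components. We use the objects of Section \ref{sec-inner} for this choice. Set
\[u\coloneqq(1-\eta)q_0+\eta(q+\lambda\ell_Z).\]
We have $\tau_A\le C(\rho+w)$, with $C$ independent of $w_0\ge0$. So we can fix $\eta$ small enough that
\begin{equation}\label{eq-outer}
u\ge K_{D\lambda}-\tfrac14\beta\lambda(\rho+w).
\end{equation}

For $\mu>0$, write $H_\mu(x)\coloneqq\inf_{0\le s\le\rho}(M(x,s)+\mu s)$. Since $M$ is nonincreasing, $K_\lambda\le H^*\le H_\lambda+(p+1)\lambda w$ on $\cN$. Take $v$ from Proposition \ref{prop-inner}, with $B=L+p+1+C_1$. Then
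\begin{equation}\label{eq-inner}
K_\lambda-(B+C_1)\lambda w\le v\le H_\lambda-L\lambda w\quad\text{on }\cN.
\end{equation}

We need two estimates. First, let $x\in\cN$. Corollary \ref{cor-izumi}(1) applies with $\sigma=\beta\rho$ and with $6\kappa\lambda$ in place of $\lambda$, provided that $w_0$ is large. It gives $M(x,s)+D\lambda s\ge M(x,\beta\rho)+2\lambda\beta\rho$ for $s\ge\beta\rho$. Therefore
\begin{equation}\label{eq-est1}
K_{D\lambda}\ge H_{2\lambda}\quad\text{on }\cN.
\end{equation}
Second, suppose that
\begin{equation}\label{eq-steep}
M(x,\beta\rho/2)-M(x,\rho/2)\ge\lambda\rho.
\end{equation}
For $s\le\beta\rho/2$, we then have $M(x,s)\ge\big(M(x,\rho/2)+\lambda\rho/2\big)+\lambda\rho/2$. For $s\ge\beta\rho/2$, we have $2\lambda s\ge\lambda s+\beta\lambda\rho/2$. Hence \eqref{eq-steep} implies
\begin{equation}\label{eq-est2}
H_{2\lambda}\ge H_\lambda+\tfrac12\beta\lambda\rho,\qquad K_{2\lambda}\ge K_\lambda+\tfrac12\beta\lambda\rho.
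\end{equation}

Let $\cN_0$ be the set of $x\in X^\circ$ where $\rho\ge2Lw$ and \eqref{eq-steep} fails. There is $C_2$ such that, for large $w_0$,
\begin{equation}\label{eq-nbhd}
x\in\cN_0\quad\Longrightarrow\quad X^\circ\cap B(x,e^{-C_2\rho(x)})\subseteq\cN.
\end{equation}
Indeed, $\rho$ and $w$ vary by $O(1)$ on this ball. For $x'$ in it, the inclusions of balls give $M(x',\beta\rho(x'))\le M(x,\beta\rho(x)/2)$ and $M(x',\rho(x')/3)\ge M(x,\rho(x)/2)$. In particular, the closure of $\cN_0$ in $X^\circ$ lies in $\cN$.

We claim that $v\le u$ on $\cN\setminus\cN_0$. If $\rho<2Lw$, then \eqref{eq-outer} and \eqref{eq-est1} give $u\ge H_\lambda-L\lambda w$. If \eqref{eq-steep} holds, then \eqref{eq-outer}, \eqref{eq-est1}, \eqref{eq-est2} and $w\le\rho$ give $u\ge H_\lambda$. In both cases the claim follows from \eqref{eq-inner}. Consequently,
\[q'\coloneqq\begin{cases}\max(u,v)&\text{on }\cN,\\u&\text{elsewhere}\end{cases}\]
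is quasi-psh on $X^\circ$, is bounded above, and has the required positivity.

We turn to the lower bound. On $\cN_0$, use \eqref{eq-inner}. Where $\rho<2Lw$, use \eqref{eq-outer}. At the remaining points \eqref{eq-steep} holds, so $u\ge K_\lambda$ by \eqref{eq-outer} and \eqref{eq-est2}. Altogether $q'\ge K_\lambda-C\lambda w$. After adding a constant to $q'$, we get $q'\ge K_\lambda-B_0'\lambda\tau_W$, with $B_0'$ independent of $w_0$.

It remains to see that $q'$ is moderate. For this, constants may depend on all the data. Put $\tau=\tau_{W\cup S}$. By Lemma \ref{lem-lower}, the region $\{\rho\ge Q\tau\}$ lies in $\cN_0$ for large $Q$. There $v\ge-C\tau$ and $u\le-C^{-1}\rho+C$. After increasing $Q$, we thus have $q'=v$ on this region.

Take $Q'\gg Q$ and suppose that $\dist(x,x')\le e^{-Q'\tau(x)}$. If $\rho(x)\ge2Q\tau(x)$, both points lie in the above region, and Lemma \ref{lem-deep} bounds $q'(x')-q'(x)$. Otherwise $\rho$, $w$ and $u$ differ by bounded amounts at the two points. If neither point is in $\cN_0$, then $q'=u$ at both. If one is in $\cN_0$, then both are in $\cN$ by \eqref{eq-nbhd}. In that case $M(x',s)$ lies between $M(x,s+1)$ and $M(x,s-1)$ for $s\le\rho(x')$. By \eqref{eq-lip}, the values of $H^*$, and hence of $v$, differ by a bounded amount. This finishes the proof.
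\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-moderate}]
Starting from $(A_1,B_1)$, Lemma \ref{lem-step} produces analytic sets $A_1\supsetneq A_2\supsetneq\cdots$ and constants $B_i$, $\eta_i$. Since $X$ is compact, $A_l=\emptyset$ for some $l$. None of these data depends on $\varphi$ or $c$. Put $D_*=D^l$ and $\eta_*=\frac12\prod_{i<l}\eta_i$.

Let $\lambda/D_*\ge4c$. Suppose that $q_0\ge K_\lambda$ is $(\theta+a\omega)$-psh and moderate along $S$, where $a\ge0$. Begin with $q^{(1)}$ from \eqref{eq-first}. Apply Lemma \ref{lem-step} successively with the parameters $\lambda/D,\dots,\lambda/D^{l-1}$, always with the same $q_0$. The result is moderate along $S$. After adding a constant, it majorizes $K_{\lambda/D_*}$, and it is $(\theta+a'\omega)$-psh with
\[a'=(1-\eta_*)a+C\lambda.\]

We iterate this construction, starting from $q_0=0$, $\lambda=1$ and a number $a$ such that $\theta+a\omega\ge0$. After $k$ rounds, the slope is $D_*^{-k}$. Since $D_*^{-1}\le\frac12\le1-\eta_*$, the loss is at most $C(1-\eta_*/2)^k$. We can continue as long as $D_*^{-k}\ge4c$; if no round is possible, we take $q=0$. This proves the theorem with $\gamma=-\log(1-\eta_*/2)/\log D_*$.
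\end{proof}

\section{Analytic singularities}\label{sec-analytic}

In this section we replace a moderate function by one with analytic singularities, with an arbitrarily small additional loss.

For an analytic set $A\subsetneq X$, let $\cA(A)$ be the space of functions on $X\setminus A$ of the form
\[\sum_ic_i\ell_{\fk a_i}+O(1),\qquad c_i\in\bfQ,\quad V(\fk a_i)\subseteq A.\]
These functions are moderate along $A$ and are $O(\tau_A)$. The space $\cA(A)$ is closed under maxima, because $\ell_{\fk a\fk b}=\ell_{\fk a}+\ell_{\fk b}+O(1)$ and $\ell_{\fk a+\fk b}=\max(\ell_{\fk a},\ell_{\fk b})+O(1)$.

We also use the following consequence of relative ampleness. If $\fk b$ is a coherent ideal on the blow-up of an ideal $\fk e$, then for large $k$ the ideal $\fk b\fk e^k$ is generated by an ideal of the base.

\begin{proposition}\label{prop-analytic}
Let $\theta'$ be a smooth real $(1,1)$-form, and let $q$ be $\theta'$-psh and moderate along $S$. For every $\varepsilon>0$, there is a $(\theta'+\varepsilon\omega)$-psh function $u\in\cA(S)$, smooth outside $S$, such that $u\ge q-\varepsilon\tau_S$.
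\end{proposition}

\begin{proof}
For an analytic set $A$ with $S\subseteq A\subsetneq X$, let $\mathrm P(A)$ be the assertion of the proposition with $A$ in place of $S$. All small parameters below are taken rational.

Choose a resolution of $X$ which is the blow-up of an ideal $\fk f$. Apply Theorem \ref{thm-dem} to the pull-back of $q$, and add a small multiple of $\ell_{\fk f}$. Since $q$ is locally bounded outside $S$, \eqref{eq-blowup} gives $\mathrm P(S\cup V(\fk f))$. By Noetherian induction, it suffices to show that $\mathrm P(A)$, for $A\ne S$, implies $\mathrm P(W)$ for some $W\subsetneq A$.

Let $Z$ be a component of $A$ not contained in $S$. Let $W$ be the union of $S$, $Z_{\mathrm{sing}}$ and the other components of $A$. Fix $\varepsilon>0$.

\smallskip
\emph{Step 1: approximation on $Z$.}
By resolution of singularities, there is an ideal $\fk e$ with zero set $W$ such that the strict transform $\wt Z$ of $Z$ under its blow-up is smooth. Apply Theorem \ref{thm-dem} to $q$ on $\wt Z$. As $q$ is moderate, \eqref{eq-mean} with $r=e^{-Q\tau_W}$, for a fixed large $Q$, gives $q\le q_m\le q+\varepsilon\tau_W+O(1)$ for large $m$. Add $C\varepsilon\ell_{\fk e}$. We obtain a $(\theta'+C\varepsilon\omega)$-psh function $v_1$ on $Z\setminus W$ such that
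\begin{equation}\label{eq-two}
q-C\varepsilon\tau_W-O(1)\le v_1\le q-\varepsilon\tau_W+O(1),
\end{equation}
with $C$ independent of $\varepsilon$. Moreover, $v_1=F|_Z+O(1)$ for some $F=\sum c_i\ell_{\fk a_i}$ with $c_i\in\bfQ$ and $V(\fk a_i)\subseteq W$.

\smallskip
\emph{Step 2: extension.}
Choose an ideal $\fk e'$ with zero set $W$ such that, on its blow-up $X'$, every $\fk a_i$ is invertible and the strict transform $Z_1$ of $Z$ is smooth. Let $\omega'$ be a Hermitian form on $X'$. The form $\theta'+C\varepsilon\omega+\ddc F$ on $X\setminus W$ extends to a smooth form $\Theta$ on $X'$, and $v_1-F$ extends to a bounded $\Theta$-psh function on $Z_1$. By Theorem \ref{thm-dem}, for any $\varepsilon'>0$ there is a smooth function $r$ on $Z_1$ with $\Theta+\varepsilon'\omega'+\ddc r>0$.

Extend $r$ smoothly to $X'$ and add a large multiple of a sum of squares of local equations of $Z_1$, glued by a partition of unity. The inequality then holds on a neighborhood of $Z_1$ in $X'$; cf.\ \cite[Proposition 3.3]{DP04}. Set
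\[v\coloneqq F+r+C'\varepsilon'\ell_{\fk e'}\in\cA(W),\]
with $C'$ chosen according to \eqref{eq-blowup} and with $\varepsilon'$ sufficiently small. Then $v$ is $(\theta'+C\varepsilon\omega)$-psh on this neighborhood outside $W$, and it satisfies \eqref{eq-two} on $Z\setminus W$, with a new constant $C$ independent of $\varepsilon$.

Put $a=-\ell_Z$ and $b=-\ell_W$. For a large integer $k$, the set $\{a>kb\}$ lies in the above neighborhood. Since $q$ and $v$ are moderate along $W$, we may also assume that $v$ satisfies \eqref{eq-two} on $\{a>kb\}$.

\smallskip
\emph{Step 3: gluing.}
Use $\mathrm P(A)$ with a parameter much smaller than $\varepsilon/k$, and add a small multiple of $\ell_Z$ and a constant. We get a $(\theta'+\varepsilon\omega)$-psh function $u\in\cA(A)$, smooth outside $A$, such that
\begin{gather*}
u\ge q-\varepsilon\tau_W\ \text{ on }\{a\le2kb\},\qquad u\ge v+2\ \text{ on }\{kb<a\le2kb\},\\
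u\le v-2\ \text{ on }\{a\ge k'b\}
\end{gather*}
for some integer $k'>2k$. Let $u'$ be the regularized maximum of $u$ and $v$ on $\{a>kb\}$, and let $u'=u$ elsewhere. Then $u'$ is smooth on $X\setminus W$ and bounded above. It is $(\theta'+C\varepsilon\omega)$-psh and satisfies $u'\ge q-C\varepsilon\tau_W-O(1)$.

To see that $u'\in\cA(W)$, add a high power of $\cI_W$ to each ideal in an expression for $u$. This gives $u^\flat\in\cA(W)$ with $u^\flat=u+O(1)$ on $\{a\le3k'b\}$. The function $a^\flat=\min(a,3k'b)$ also belongs to $\cA(W)$. Since $|u^\flat-v|=O(b)$, for a large integer $l$ we have
\[u'=\max\big(u^\flat-l(a^\flat-k'b)^+,\ v-l(2kb-a^\flat)^+\big)+O(1).\]
Indeed, up to bounded terms, both sides equal $u$ on $\{a\le2kb\}$, $\max(u,v)$ on $\{2kb\le a\le k'b\}$, and $v$ on $\{a\ge k'b\}$. As $\varepsilon$ was arbitrary, $\mathrm P(W)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
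Take $q$ from Theorem \ref{thm-moderate}, and take $u$ from Proposition \ref{prop-analytic} with $\theta'=\theta+Cc^\gamma\omega$. Write $u=F+O(1)$, where $F=\sum c_i\ell_{\fk a_i}$. Let $\mu\colon X'\to X$ be the normalized blow-up of $\fk e=\cI_S\prod\fk a_i$, and write $\fk e\cO_{X'}=\cO_{X'}(-E)$.

Up to a smooth term, $F\circ\mu$ is locally the logarithm of the modulus of an equation of a $\bfQ$-Cartier divisor $G$ supported over $S$. This divisor is effective, since $u$ is bounded above. The function $(u-F)\circ\mu$ extends to a bounded quasi-psh function on $X'$. Restricting it to a curve $\Gamma$ in a fiber of $\mu$ gives $-G\cdot\Gamma\ge0$. So $-G$ is $\mu$-nef, and $-(G+\varepsilon'E)$ is $\mu$-ample for every rational $\varepsilon'>0$.

For sufficiently divisible $m$, the ideal $\fk a=\mu_*\cO_{X'}(-m(G+\varepsilon'E))$ therefore has zero set $S$ and satisfies
\[u_1\coloneqq u+\varepsilon'\ell_{\fk e}=\tfrac1m\log|\fk a|+O(1).\]
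Thus $u_1$ has analytic singularities along $S$. For small $\varepsilon'$, it is $(\theta'+2\varepsilon\omega)$-psh and $u_1\ge\varphi-2\varepsilon\tau_S$. By Corollary \ref{cor-izumi}(2), $u_1\ge(1+2\varepsilon/\delta)\varphi-O(1)$. Choose $\varepsilon$ small enough, with $\varepsilon/\delta$ rational. Then $\psi=(1+2\varepsilon/\delta)^{-1}u_1+\mathrm{const}$ has the required properties.
\end{proof}

\section{Non-nef and non-K\"ahler loci}\label{sec-loci}

We now assume that $\omega$ is K\"ahler and apply Theorem \ref{thm-A} to cohomology classes.

\begin{proof}[Proof of Theorem \ref{thm-B}]
(1) Let $E$ be the intersection of the sets $E_+(\varphi)$ over all K\"ahler currents $\theta+\ddc\varphi$. If $\varphi$ has analytic singularities, then $E_+(\varphi)$ is its polar set. Hence $E\subseteq\bfB_+(\alpha)$.

Conversely, suppose that $\theta+\ddc\varphi\ge\varepsilon\omega$. Apply Theorem \ref{thm-A} to the form $\theta-\varepsilon\omega$, with $Cc^\gamma<\varepsilon$. We obtain a K\"ahler current in $\alpha$ with analytic singularities along $E_c(\varphi)\subseteq E_+(\varphi)$. Hence $\bfB_+(\alpha)\subseteq E$.

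By the Noetherian property, $\bfB_+(\alpha)$ is the intersection of the polar sets of finitely many K\"ahler currents with analytic singularities. The regularized maximum of their potentials defines a K\"ahler current with analytic singularities along $\bfB_+(\alpha)$.

(2) We may take $Y$ K\"ahler. Write $\nu(\beta,y)$ for the minimal multiplicity of a pseudoeffective class $\beta$ at $y\in Y$. By definition, $x\notin\NNef(\alpha)$ means that $\nu(\pi^*\alpha,y)=0$ for every $y\in\pi^{-1}(x)$. We use the following facts from \cite[\S3]{Bou04}. The number $\nu(\beta,y)$ is subadditive and lower semicontinuous in $\beta$. It is at most the Lelong number at $y$ of any positive current in $\beta$. If $\beta$ is big, it equals the Lelong number of a positive current with minimal singularities.

Let $x\notin\bfB_-(\alpha)$. For each $\varepsilon>0$, the class $\alpha+\varepsilon\{\omega\}$ contains a positive current which is smooth near $x$. So the minimal multiplicities of its pull-back vanish over $x$. Letting $\varepsilon\to0$, we get $x\notin\NNef(\alpha)$.

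Conversely, let $x\notin\NNef(\alpha)$ and $\varepsilon>0$. The class $\pi^*(\alpha+\varepsilon\{\omega\})$ is big, and its minimal multiplicities vanish over $x$. It therefore contains a positive current with zero Lelong numbers along $\pi^{-1}(x)$. By normality, the potential of this current descends to a $(\theta+\varepsilon\omega)$-psh function $\varphi$ on $X$, and $x\notin E_+(\varphi)$. The current $\theta+2\varepsilon\omega+\ddc\varphi$ is K\"ahler, so (1) gives $x\notin\bfB_+(\alpha+2\varepsilon\{\omega\})$. As $\varepsilon$ was arbitrary, $x\notin\bfB_-(\alpha)$.
\end{proof}

\end{document}
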